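\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[top=4cm, bottom=3cm, left=3.3cm, right=3.3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\sier}{Sierpi\'nski }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheoremstyle{citing}{3pt}{3pt}{\itshape}{}{\bfseries}{}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{varthm}{}

\title[Recognizing 3-manifold groups from Morse boundaries]{Recognizing cusped hyperbolic 3-manifold groups from their Morse boundaries}
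\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study finitely generated groups whose Morse boundary is an $\omega$-\sier curve, the space that Charney, Cordes and Sisto obtained from cusped hyperbolic 3-manifolds. We show that every such group is hyperbolic relative to virtually $\Z^2$ subgroups, with Bowditch boundary a $2$-sphere. Together with the recent solution of Cannon's conjecture, this implies that a finitely generated, virtually torsion-free group has this Morse boundary if and only if it is virtually the fundamental group of a cusped hyperbolic 3-manifold. For groups of type $F_n$, we also deduce relative hyperbolicity from the higher-dimensional analogues of the $\omega$-\sier curve.
\end{abstract}

\maketitle

\section{Introduction}

A hyperbolic group can sometimes be recognized from the homeomorphism type of its boundary alone. If the boundary is a Cantor set then the group is virtually free, and if it is a circle then the group is virtually Fuchsian \cite{Tuk88,Gab92,CJ94}. The corresponding statement for the $2$-sphere is Cannon's conjecture, which is proved in the recent preprint \cite{OAI26}. Kapovich and Kleiner \cite{KK00} reduced the case of the \sier curve to that of the sphere.

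The Morse boundary $\partial_M G$ of \cite{CS15,Cor17} extends the Gromov boundary to all finitely generated groups $G$, and one would like to know whether it too can recognize groups. If it is compact and non-empty then $G$ is hyperbolic \cite{CD19}, so the question is about non-compact boundaries. The first of these to be identified were found by Charney, Cordes and Sisto \cite{CCS}. They showed that many right-angled Artin groups and graph manifold groups have as boundary one particular direct limit of Cantor sets, the $\omega$-Cantor space, and that cusped hyperbolic 3-manifold groups have as boundary one particular direct limit of \sier curves, the $\omega$-\sier curve.

The $\omega$-Cantor space says little about the group. It is the boundary of both $\Z^2*\Z$ and the fundamental group of a non-geometric graph manifold, so it does not even detect relative hyperbolicity. This is not surprising, since the Morse boundary discards every direction in which the group fails to be hyperbolic. Accordingly, earlier results that go from the boundary back to the group use more than its topology, or recover less than the group. In \cite{CCM19} one is given a homeomorphism of boundaries with metric control, in \cite{PSS26} a candidate peripheral structure is given in advance, and in \cite{KMZ,CKR} one recovers subgroups from connected components. Zbinden \cite{Zbi} classified the Morse boundaries of closed 3-manifold groups. In this paper we show that the $\omega$-\sier curve behaves like the circle and the sphere: it singles out the groups in which it was discovered.

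\subsection*{The $\omega$-\sier curve and cusped hyperbolic 3-manifolds}
Our main application is the following.

\begin{theorem}\label{thm:kleinian}
Let $G$ be a finitely generated, virtually torsion-free group. Then $\partial_M G$ is an $\omega$-\sier curve if and only if a finite-index subgroup of $G$ is the fundamental group of a non-compact hyperbolic $3$-manifold of finite volume.
\end{theorem}

The ``if'' direction is \cite[Theorem 1.5]{CCS}. Schwartz \cite{Sch95} proved that this class of groups is quasi-isometrically rigid, and Theorem \ref{thm:kleinian} says that a single topological invariant already characterizes it. We deduce the ``only if'' direction from the next theorem, which is the main result of the paper.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated group such that $\partial_M G$ is an $\omega$-\sier curve. Then $G$ is hyperbolic relative to a non-empty finite collection of virtually $\Z^2$ subgroups, and its Bowditch boundary is a $2$-sphere. In particular, $G$ is finitely presented.
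\end{theorem}

Here $G$ is not assumed to satisfy any curvature condition, or any finiteness condition other than finite generation, and it may have torsion. Theorem \ref{thm:main} does not depend on Cannon's conjecture. We use \cite{OAI26} only to pass from Theorem \ref{thm:main} to Theorem \ref{thm:kleinian}, through the work of Groves, Manning and Sisto \cite{GMS19}. Their theorem requires free abelian peripheral subgroups, which is the reason for the hypothesis on torsion in Theorem \ref{thm:kleinian}. We do not remove that hypothesis.

To prove Theorem \ref{thm:main} one has to recover the cusps, which the Morse boundary does not contain, and there are two difficulties. The first is to find a compact space on which $G$ acts. An $\omega$-\sier curve maps injectively onto a dense subset of $\Sph^2$, but its topology is much finer than the one induced from the sphere. We show that all of its homeomorphisms nevertheless extend to $\Sph^2$, and that $G$ acts there as a convergence group.

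The second difficulty is that a convergence action of a finitely generated group need not be geometrically finite, as degenerate Kleinian groups show. So we must rule out the abstract counterpart of a degenerate end, without having a 3-manifold to work in. For a finitely presented group this follows from a linking argument: a geodesic that stays far from the orbit of $G$ would link a loop in the Cayley graph, while the relators are too small to cross it. For a finitely generated group we need a substitute for Scott's compact core theorem. We attach to each thin part of the space of triples a finitely generated subgroup, and show that its limit set is totally disconnected. Planarity makes this subgroup finitely presented, and an accessibility theorem of Bowditch \cite{Bow02} then applies.

\subsection*{Higher dimensions}
It is asked in \cite{CCS} whether cusped hyperbolic manifolds of higher dimension have as Morse boundaries suitable limits of \sier spaces. We define such limits in Definition \ref{def:omega}, and the linking argument gives a result in the converse direction. Recall that a group has \emph{type $F_n$} if it has a classifying space with finite $n$-skeleton.

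\begin{theorem}\label{thm:higher}
Let $n\geq 2$, and let $G$ be a group of type $F_n$ such that $\partial_M G$ is homeomorphic to an $\omega$-\sier space in $\Sph^n$. Then $G$ is hyperbolic relative to a non-empty finite collection of subgroups, with Bowditch boundary $\Sph^n$. Each of these subgroups acts properly and cocompactly on $\R^n$ and has empty Morse boundary.
\end{theorem}

We do not know whether finite generation suffices when $n\geq 3$. Our proof for $n=2$ uses the uniformization of planar surfaces.

\subsection*{Outline}
Section 2 collects what we need about Morse boundaries and convergence groups. In Section 3 we complete $\omega$-\sier spaces to spheres, and in Section 4 we show that the resulting action is a convergence action. Section 5 contains the linking argument, and Section 6 treats groups that are only finitely generated. The three theorems are proved in Section 7.

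\section{Background}\label{sec:background}

\subsection{Morse boundary}

Throughout, $G$ is a finitely generated group, $X$ is its Cayley graph with respect to a finite symmetric generating set, and $|g|$ is the word length of $g$. Our conventions are those of \cite{Cor17,CSZ24}.

A geodesic is \emph{$N$-Morse} if every $(\lambda,c)$-quasi-geodesic with endpoints on it stays within $N(\lambda,c)$ of the subsegment between those endpoints. The \emph{stratum} $\partial^N_M G$ is the set of asymptotic classes of $N$-Morse rays based at $1$, topologized by uniform convergence of rays on compact sets. The Morse boundary $\partial_M G$ is the direct limit of the strata, and $G$ acts on it by homeomorphisms. We will use the following facts.

\begin{lemma}[\cite{Cor17,CCM19,CD19}]\label{lem:basic}
\leavevmode
\begin{enumerate}
\item The strata are compact, and every compact subset of $\partial_M G$ lies in a stratum.
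\item Any two distinct points of $X\cup\partial_M G$ are joined by a geodesic. For each $N$ there are $N'$ and $R$ such that, if a geodesic triangle with vertices in $X\cup\partial_M G$ has two $N$-Morse sides, then it is $R$-slim and its third side is $N'$-Morse. Also, a geodesic with the same endpoints as an $N$-Morse geodesic is $N'$-Morse and within Hausdorff distance $R$ of it.
\end{enumerate}
\end{lemma}

Let $K\subseteq\partial_M G$ be compact. By Lemma \ref{lem:basic} we can fix $R(K)$ so that every triangle with vertices $1,x,y$, where $x,y\in K$, is $R(K)$-slim, and so that any two rays from $1$ to the same point of $K$ are $R(K)$-close. For $g\in G$ and $r\geq0$ we define the \emph{shadow}
$$\Sh_K(g,r)=\{x\in K : \text{some geodesic ray from $1$ to $x$ passes within $r$ of $g$}\}.$$
The next lemma says that compact sets behave like boundaries of hyperbolic spaces. In our applications $d$ will be the round metric of a sphere.

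\begin{lemma}\label{lem:shadows}
Let $d$ be a metric on the set $\partial_M G$ such that the identity map $\partial_M G\to(\partial_M G,d)$ is continuous, and let $K\subseteq\partial_M G$ be compact.
\begin{enumerate}
\item For each $\epsilon>0$ there is $r$ such that every geodesic joining points $x,y\in K$ with $d(x,y)\geq\epsilon$ passes within $r$ of $1$.
\item For each $r$, we have $\diam\Sh_K(g,r)\to0$ as $|g|\to\infty$.
\item For each $r$ there is a compact set $K'\subseteq \partial_M G$ which contains $gK\cup g^{-1}K$ whenever $\Sh_K(g,r)\neq\emptyset$.
\item For each $r$ there is $\epsilon>0$ such that, if a geodesic joining $x,y\in K$ passes within $r$ of $g$, then $d(g^{-1}x,g^{-1}y)\geq\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) and (2), suppose that $x_k,y_k\in K$ are either joined by geodesics whose distance from $1$ diverges, or lie in $\Sh_K(g_k,r)$ with $|g_k|\to\infty$. In both cases slimness shows that the rays to $x_k$ and $y_k$ stay uniformly close on longer and longer initial segments. Subsequential limits of these rays are therefore asymptotic, so $d(x_k,y_k)\to0$.

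For (3), if $\Sh_K(g,r)\neq\emptyset$ then Lemma \ref{lem:basic}(2) shows that the geodesics from $1$ to $g^{\pm1}$ are Morse with gauge depending only on $K$ and $r$. Applying it again to the triangles with vertices $1,g^{\pm1},g^{\pm1}x$, for $x\in K$, places $g^{\pm1}K$ in a fixed stratum.

For (4), slimness puts $x$ or $y$ in $\Sh_K(g,r+R(K))$. By (3), the points $g^{-1}x$ and $g^{-1}y$ lie in a fixed compact set, and they are joined by a geodesic passing within $r$ of $1$. Such geodesics are uniformly Morse, and any sequence of them subconverges to a geodesic line. The endpoints subconverge to the two endpoints of that line, which are distinct.
\end{proof}

\subsection{Convergence groups}

Let $G$ act by homeomorphisms on a compact metric space $(M,d)$. A sequence $(g_k)$ of distinct elements is \emph{collapsing}, with \emph{attracting point} $\xi^+$ and \emph{repelling point} $\xi^-$, if $g_k\to\xi^+$ uniformly on compact subsets of $M-\{\xi^-\}$. In that case $g_k^{-1}\to\xi^-$ uniformly on compact subsets of $M-\{\xi^+\}$. We say that $G$ is a \emph{convergence group} if every sequence of distinct elements has a collapsing subsequence. This is equivalent to proper discontinuity of the action on the space of triples of distinct points \cite{Bow99}. We do not require the action to be faithful, but its kernel is necessarily finite.

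The \emph{limit set} is the set of all attracting points. The group acts properly discontinuously on its complement. If the limit set has more than two points, then it is perfect and the action on it is minimal \cite{Tuk94}.

A point $x$ is \emph{conical} if it is the repelling point of a collapsing sequence $(g_k)$ for which $g_kx$ stays away from the attracting point. It is \emph{bounded parabolic} if its stabilizer is infinite and acts properly and cocompactly on $M-\{x\}$. No point is both \cite{Tuk98}. A minimal convergence action is \emph{geometrically finite} if every point is conical or bounded parabolic.

\begin{definition}
A pair of distinct points $a,b\in M$ is \emph{$\delta$-pinched} if $d(ga,gb)<\delta$ for all $g\in G$.
\end{definition}

Thus the action is cocompact on pairs of distinct points exactly when, for some $\delta>0$, there are no $\delta$-pinched pairs. For a Kleinian group, pinched pairs correspond to geodesics that stay far from an orbit. We will use three results from the literature.

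\begin{theorem}[\cite{Tuk98,Ger09,Yam04,Bow98}]\label{thm:pairs}
A minimal convergence action of $G$ on a perfect compact metric space $M$ is geometrically finite if and only if it is cocompact on pairs. Suppose that this holds and that the stabilizers of bounded parabolic points are finitely generated. Then these stabilizers form finitely many conjugacy classes, and $G$ is hyperbolic relative to a set of representatives, with Bowditch boundary $M$. If there are no bounded parabolic points, then $G$ is hyperbolic.
\end{theorem}

\begin{theorem}[\cite{Bow02}]\label{thm:cantor}
A minimal convergence action of a finitely presented group on a Cantor set is geometrically finite.
\end{theorem}

\begin{theorem}[see {\cite[Theorem 3.1]{HW}}]\label{thm:surface}
A properly discontinuous action by homeomorphisms on a connected surface preserves a complete metric of constant curvature.
\end{theorem}

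\section{Completions of $\omega$-\sier spaces}\label{sec:completion}

In this section we show that an $\omega$-\sier space determines the sphere in which it sits. No groups are involved yet.

Let $n\geq2$, and give $\Sph^n$ the round metric $d$. A \emph{\sier space} in $\Sph^n$ is a set $S=\Sph^n-\bigcup_j D_j$, where the $D_j$ are the interiors of pairwise disjoint closed topological $n$-balls whose diameters tend to $0$ and whose union is dense. We call the $D_j$ the \emph{holes} of $S$. They are the components of $\Sph^n-S$.

\begin{definition}\label{def:omega}
An \emph{$\omega$-\sier space in $\Sph^n$} is a direct limit $Z=\varinjlim S_m$, where $S_1\subseteq S_2\subseteq\cdots$ are \sier spaces in $\Sph^n$ such that
\begin{enumerate}
\item the closure of each hole of $S_{m+1}$ is disjoint from $S_m$, and
\item each hole of $S_m$ has diameter less than $1/m$.
\end{enumerate}
\end{definition}

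\begin{remark}\label{rem:curve}
In \cite{CCS}, an $\omega$-\sier curve is a direct limit of \sier curves in which the peripheral circles of consecutive terms are disjoint. When $n=2$, condition (1) implies this. Sequences as in Definition \ref{def:omega} exist: to pass from $S_m$ to $S_{m+1}$, place in each closed hole a \sier curve that has the boundary of the hole as a peripheral circle and has small holes otherwise. All $\omega$-\sier curves are homeomorphic \cite[Theorem 5.6]{CCS}, so every one of them is homeomorphic to an $\omega$-\sier space in $\Sph^2$.
\end{remark}

The inclusion $Z\to\Sph^n$ is continuous and injective with dense image, but it is not an embedding. A subset is compact in $Z$ exactly when it is a closed subset of some $S_m$. In particular, $Z$ is not compact. We will prove:

\begin{theorem}\label{thm:extension}
Every homeomorphism of an $\omega$-\sier space in $\Sph^n$ extends uniquely to a homeomorphism of $\Sph^n$.
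\end{theorem}

For a single \sier curve, the existence of extensions goes back to Whyburn \cite{Why58}, and it is used in \cite{KK00}. One can think of $\Sph^n$ as a compactification of $Z$ by ends in the manner of Freudenthal \cite{Fre42}, although we will not need this description. The proof rests on two simple lemmas, both of which will be used again. The first one pushes maps off the holes.

\begin{lemma}\label{lem:push}
Let $P$ be a compact metrizable space of dimension at most $n-1$, and let $f\colon P\to\Sph^n$ be continuous. For each $m\geq2$ there is a continuous map $f_m\colon P\to S_m$ which is within $1/m$ of $f$, agrees with $f$ on $f^{-1}(S_m)$, and sends the rest of $P$ into $S_m-S_{m-1}$.
\end{lemma}

\begin{proof}
Let $D$ be a hole of $S_m$. Since $\partial D$ is an $(n-1)$-sphere and $\dim P\leq n-1$, the restriction of $f$ to $f^{-1}(\partial D)$ extends to a map $f^{-1}(\overline D)\to\partial D$ by \cite[Theorem VI 4]{HW41}. Replace $f$ by this extension on $f^{-1}(\overline D)$, one hole at a time. The resulting maps converge uniformly because the diameters of the holes tend to $0$. The limit has the stated properties by conditions (1) and (2) of Definition \ref{def:omega}.
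\end{proof}

The second one says that a connected set cannot be large without meeting $S_l$ in a large set.

\begin{lemma}\label{lem:small}
If $A\subseteq\Sph^n$ is connected and $\diam(A\cap S_l)\leq 1/l$, then $\diam A\leq 3/l$.
\end{lemma}

\begin{proof}
This is clear if $A$ lies in a hole of $S_l$. Otherwise $A$ meets the boundary of every hole that it meets, so each point of $A$ is within $1/l$ of $A\cap S_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extension}]
It suffices to show that every homeomorphism $h$ of $Z$ is uniformly continuous for $d$. Indeed, $h$ and $h^{-1}$ then extend continuously to $\Sph^n$, and by density the extensions are unique and inverse to each other.

Fix $l$. The set $C=h^{-1}(S_l)$ is compact in $Z$, so there is $\delta>0$ such that $h$ sends subsets of $C$ of diameter less than $\delta$ to sets of diameter at most $1/l$. Let $x,y\in Z$ with $d(x,y)<\delta$, and let $f$ be a shortest path in $\Sph^n$ from $x$ to $y$. Choose $m$ with $C\cup\{x,y\}\subseteq S_{m-1}$. By Lemma \ref{lem:push}, $f_m$ is a path in $Z$ from $x$ to $y$ which meets $C$ in the same set as $f$ does. Hence $h\circ f_m$ is a path from $h(x)$ to $h(y)$ which meets $S_l$ in a set of diameter at most $1/l$. Lemma \ref{lem:small} gives $d(h(x),h(y))\leq3/l$.
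\end{proof}

\section{From the Morse boundary to a convergence action}\label{sec:convergence}

\emph{From now on, $G$ is a finitely generated group and $\partial_M G$ is identified with an $\omega$-\sier space $Z=\varinjlim S_m$ in $\Sph^n$.} By Theorem \ref{thm:extension}, the action of $G$ on $Z$ extends to an action on $\Sph^n$. Lemma \ref{lem:shadows} applies to the round metric. The goal of this section is:

\begin{theorem}\label{thm:convergence}
The group $G$ acts on $\Sph^n$ as a convergence group.
\end{theorem}

Weak forms of convergence dynamics are known on general Morse boundaries \cite{Mur19,Liu21}. They concern sequences that travel in Morse directions, whereas here we must also handle sequences that go into what will turn out to be the cusps. For this we follow the images of certain continua in $Z$.

A map $\Sph^{n-1}\to\Sph^n-\{x,y\}$ is \emph{essential} if it is not null-homotopic. The image of an essential map separates $x$ from $y$, since the complement of a polygonal arc in $\Sph^n$ is contractible.

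\begin{lemma}\label{lem:nets}
For each $0<\epsilon<1$ there are a compact set $K\subseteq Z$ and $\eta>0$ with the following property. For every $B\subseteq\Sph^n$ with $\diam B<\eta$, there is a continuum $C\subseteq K-B$ such that all components of $\Sph^n-C$ have diameter less than $\epsilon$.
\end{lemma}

\begin{proof}
Fix $b\in\Sph^n$. Cover $\Sph^n$ by finitely many open round balls $B_i$ of radius $\epsilon/8$ with $b\notin\partial B_i$. Let $P$ be a connected union of the spheres $\partial B_i$ and finitely many geodesic arcs, with $b\notin P$. Choose $m$ so large that $1/m$ is less than both $d(b,P)$ and $\epsilon/8$, and so that every point of $\Sph^n$ lies in some $B_i$ at distance more than $1/m$ from $\partial B_i$. Apply Lemma \ref{lem:push} to the inclusion $f$ of $P$, and set $C_b=f_m(P)$. This is a continuum in $Z$ which misses $b$.

Given $x$, choose $B_i$ as above. If $d(x,y)>3\epsilon/8$, then $f_m|_{\partial B_i}$ is homotopic to the inclusion of $\partial B_i$ in $\Sph^n-\{x,y\}$, and hence is essential. So the components of $\Sph^n-C_b$ have diameter less than $\epsilon$.

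Finitely many of the open sets $\Sph^n-C_b$ cover $\Sph^n$. Let $K$ be the union of the corresponding continua, and let $\eta$ be a Lebesgue number for this cover.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convergence}]
Fix $0<\epsilon<1$. We claim that for all but finitely many $g\in G$ there is a ball $\Delta$ such that both $\Delta$ and $g^{-1}(\Sph^n-\Delta)$ have diameter less than $\epsilon$. This suffices. Indeed, given distinct elements $g_k$, we can then pass to a subsequence along which these two sets shrink to points $\xi^+$ and $\xi^-$, and this subsequence is collapsing.

Let $K$ and $\eta$ be given by Lemma \ref{lem:nets}, and choose $l$ with $6/l<\epsilon$. By Lemma \ref{lem:shadows}(1) there is $r$ such that geodesics joining points of $S_l$ at distance at least $1/l$ pass within $r$ of $1$. Set
$$B=\Sh_K(g^{-1},r+R(K)).$$
By Lemma \ref{lem:shadows}(2), $\diam B<\eta$ for all but finitely many $g$. For such $g$, let $C\subseteq K-B$ be the continuum from Lemma \ref{lem:nets}.

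Suppose that $x,y\in C$ satisfy $gx,gy\in S_l$ and $d(gx,gy)\geq 1/l$. Then a geodesic from $x$ to $y$ passes within $r$ of $g^{-1}$, and by slimness $x$ or $y$ lies in $B$, a contradiction. Thus $\diam(gC\cap S_l)\leq1/l$. By Lemma \ref{lem:small}, $gC$ lies in a closed round ball $\Delta$ of radius $3/l$. The set $g^{-1}(\Sph^n-\Delta)$ is connected and disjoint from $C$, so it has diameter less than $\epsilon$.
\end{proof}

We next check that the dynamics on the sphere agrees with the geometry of Morse rays.

\begin{lemma}\label{lem:rays}
For each compact set $K\subseteq Z$ there is $\epsilon_0>0$ with the following property. Let $x_k\in K$ converge to $x$, and let $(g_k)$ be collapsing, with attracting point $\xi^+$ and repelling point $\xi^-$.
\begin{enumerate}
\item If $x_k\in\Sh_K(g_k,r)$ for some fixed $r$ and all $k$, then $\xi^+=x$.
\item If each $g_k$ lies on a geodesic ray from $1$ to $x_k$, then $\liminf d(g_k^{-1}x_k,\xi^-)\geq\epsilon_0$.
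\end{enumerate}
\end{lemma}

\begin{proof}
We may enlarge $K$ so that it has at least three points.

(1) Choose distinct $u,v\in K-\{\xi^-\}$. By Lemma \ref{lem:shadows}(3), the points $g_ku$, $g_kv$ and $x_k$ lie in a fixed compact set $K'\subseteq Z$. The translate by $g_k$ of a geodesic from $u$ to $v$ passes at a fixed distance from $g_k$. By slimness there is $r'\geq r$ such that, for each $k$, the shadow $\Sh_{K'}(g_k,r')$ contains $g_ku$ or $g_kv$. It also contains $x_k$, and its diameter tends to $0$. Since $g_ku$ and $g_kv$ both converge to $\xi^+$, we get $\xi^+=x$.

(2) Let $R=R(K)$, and let $\epsilon_0$ be the constant of Lemma \ref{lem:shadows}(4) for $r=R$. Choose $v\in K-\{x\}$. The shadows $\Sh_K(g_k,R)$ shrink to $x$, so eventually they do not contain $v$. By slimness, a geodesic from $v$ to $x_k$ then passes within $R$ of $g_k$. Thus $d(g_k^{-1}v,g_k^{-1}x_k)\geq\epsilon_0$. By (1) we have $v\neq\xi^+$, so $g_k^{-1}v\to\xi^-$.
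\end{proof}

Taking $x_k=x$, and recalling that $Z$ is dense, we obtain:

\begin{cor}\label{cor:conical}
Every point of $Z$ is conical. The limit set of $G$ is $\Sph^n$, so the action is minimal.
\end{cor}

\section{Linking spheres}\label{sec:linking}

By Theorem \ref{thm:pairs}, what remains is to rule out pinched pairs. In this section we do so for groups of type $F_n$, and we extract what the argument gives when $G$ is only finitely generated. The use of linking is in the spirit of the coarse Alexander duality of \cite{KK05}, but we work directly on the sphere.

Let $E$ be a connected CW complex with vertex set $G$, on which $G$ acts freely with finitely many orbits of cells. Choose elements $g_e\in G$, equivariantly in the open cells $e$ of $E$, with $g_e=g$ when $e$ is the vertex $g$. There is a finite set $T\subseteq G$ such that $g_{e'}\in g_eT$ whenever $e'$ meets the closure of $e$. Fix also two distinct points $z_1,z_2\in Z$.

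\begin{definition}
Let $a\in\Sph^n$ and $\rho>0$. A continuous map $\psi\colon E\to\Sph^n$ is \emph{$(a,\rho)$-avoiding} if $d(g_e^{-1}\psi(p),g_e^{-1}a)\geq\rho$ for every open cell $e$ and every $p\in e$.
\end{definition}

In other words, each cell stays away from $a$ when viewed from a nearby group element. Such maps exist with a constant that does not depend on $a$.

\begin{lemma}\label{lem:avoiding}
There is $\rho>0$ such that for every $a\in\Sph^n$ there is an $(a,\rho)$-avoiding map $\psi\colon E\to\Sph^n$ with $\psi(g)\in\{gz_1,gz_2\}$ for all vertices $g$.
\end{lemma}

\begin{proof}
Set $\rho_0=d(z_1,z_2)/2$. Since $T$ is finite, we can choose $\rho_0>\rho_1>\cdots>0$ so that $d(x,y)\geq\rho_{j-1}$ implies $d(tx,ty)\geq\rho_j$ for all $t\in T$.

We define $\psi$ skeleton by skeleton, so that the required inequality holds with constant $\rho_j$ on $j$-cells. For a vertex $g$, set $\psi(g)=gz_i$, where $i$ is chosen with $d(z_i,g^{-1}a)\geq\rho_0$. If $e$ is a $j$-cell, then by induction and the choice of $\rho_j$, the map $g_e^{-1}\psi$ sends the boundary of $e$ into $\{y: d(y,g_e^{-1}a)\geq\rho_j\}$. This set is a closed ball, so we can extend over $e$ with values in it. Finally, take $\rho=\rho_{\dim E}$.
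\end{proof}

We now show that avoiding maps produce spheres that separate any two given points.

\begin{lemma}\label{lem:link}
Suppose that $E$ is $(n-2)$-connected, and let $\psi\colon E\to\Sph^n$ be $(a,\rho)$-avoiding. For every $b\neq a$ there is a map $\beta\colon\Sph^{n-1}\to E$ such that $\psi\circ\beta$ is an essential map to $\Sph^n-\{a,b\}$.
\end{lemma}

\begin{proof}
Applying Lemma \ref{lem:push} to a round sphere separating $a$ from $b$, we find a map $J\colon\Sph^{n-1}\to Z$ which is essential in $\Sph^n-\{a,b\}$. Let $K$ be its image and let $R=R(K)$. It suffices to find maps $\beta_L$ such that $\psi\circ\beta_L\to J$ uniformly as $L\to\infty$.

Fix an integer $L$. By Lemma \ref{lem:shadows}(4) with $g=1$, we can triangulate $\Sph^{n-1}$ so finely that, whenever $p,q$ lie in a common simplex and $J(p)\neq J(q)$, no geodesic from $J(p)$ to $J(q)$ passes within $L+R$ of $1$. For a vertex $v$, let $\beta_L(v)$ be the element of length $L$ on a ray from $1$ to $J(v)$. By slimness, $\beta_L(v)$ is within $R$ of every ray from $1$ to $J(p)$, for all $p$ in a simplex containing $v$. In particular, adjacent vertices have images at distance at most $2R$.

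Since $E$ is $(n-2)$-connected, the $(n-2)$-skeleton of any finite subcomplex is null-homotopic in a larger finite subcomplex. Using this and cocompactness, we can extend $\beta_L$ skeleton by skeleton so that the following holds, for a constant $r$ independent of $L$: if $p$ lies in a simplex with vertex $v$, and $\beta_L(p)$ lies in the open cell $e$, then $g_e$ is within $r$ of $\beta_L(v)$. For such $p$ and $e$ we have
$$J(p)\in\Sh_K(g_e,r+R)\qquad\text{and}\qquad |g_e|\geq L-r.$$

Suppose that $\psi\circ\beta_L$ does not converge uniformly to $J$. Then there are $L_k\to\infty$ and points $p_k$ such that $w_k=\psi(\beta_{L_k}(p_k))$ stays a definite distance from $J(p_k)$. Let $g_k$ be the element $g_e$ for the cell containing $\beta_{L_k}(p_k)$. After passing to a subsequence, $J(p_k)\to x\in K$ and $(g_k)$ is collapsing. Its attracting point is $x$, by Lemma \ref{lem:rays}(1). Since $a\neq x$, the points $g_k^{-1}a$ converge to the repelling point. As $\psi$ is avoiding, the points $g_k^{-1}w_k$ therefore stay away from the repelling point. Hence $w_k=g_k(g_k^{-1}w_k)\to x$, a contradiction.
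\end{proof}

\begin{proposition}\label{prop:Fn}
If $G$ has type $F_n$, then it acts cocompactly on pairs in $\Sph^n$.
\end{proposition}

\begin{proof}
Take $E$ to be the $n$-skeleton of the universal cover of a classifying space with one vertex and finite $n$-skeleton. Then $E$ is $(n-1)$-connected. Let $\rho$ be given by Lemma \ref{lem:avoiding}, and suppose that $a,b$ is a $\rho$-pinched pair. An $(a,\rho)$-avoiding map $\psi$ misses both $a$ and $b$, because $d(g_e^{-1}a,g_e^{-1}b)<\rho$ for all $e$. Every map $\beta\colon\Sph^{n-1}\to E$ is null-homotopic, so $\psi\circ\beta$ is null-homotopic in $\Sph^n-\{a,b\}$. This contradicts Lemma \ref{lem:link}.
\end{proof}

When $n=2$ we can use the Cayley graph as $E$, with no finiteness hypothesis. This shows that the translates of a single compact subset of $Z$ suffice to separate all pairs of points.

\begin{proposition}\label{prop:uniform_loops}
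Let $n=2$. There is $m$ such that any two distinct points of $\Sph^2$ are separated by the image of a loop that misses them and is contained in $G S_m=\bigcup_{g\in G}gS_m$.
\end{proposition}

\begin{proof}
Take $E=X$, and let $\rho$ be given by Lemma \ref{lem:avoiding}. Choose $m\geq 2$ so that $1/m<\rho/2$ and $S_m$ contains the finite set $T\{z_1,z_2\}$. Given $a\neq b$, let $\psi$ be the map provided by that lemma. For each edge $e$, the path $g_e^{-1}\psi|_{\overline e}$ has its endpoints in $S_m$. Push it into $S_m$ by Lemma \ref{lem:push}, which fixes the endpoints, and translate it back by $g_e$. This gives an $(a,\rho/2)$-avoiding map $X\to\Sph^2$ with image in $GS_m$. Now apply Lemma \ref{lem:link}.
\end{proof}

\section{Thin triples}\label{sec:thin}

Throughout this section $n=2$. We will remove the hypothesis of finite presentation from Proposition \ref{prop:Fn}.

\begin{proposition}\label{prop:fg}
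If $G$ is finitely generated and $n=2$, then $G$ acts cocompactly on pairs in $\Sph^2$.
\end{proposition}

\subsection{Setup and notation}
Let $\Theta$ be the space of ordered triples of distinct points of $\Sph^2$. It is homeomorphic to $\mathrm{PSL}_2(\mathbb C)$, so it is a connected manifold with finite fundamental group. As usual in the theory of convergence groups \cite{Tuk94,Bow99}, it serves as a replacement for $\mathbb H^3$. The group $G$ acts properly discontinuously on it.

For $t\in\Theta$, let $\sep(t)$ be the least distance between two points of $t$. We call $t$ \emph{$\delta$-thin} if $\sep(gt)<\delta$ for all $g\in G$. The set $\{\sep\geq\delta\}$ is compact, so the $\delta$-thin triples form an open $G$-invariant set.

For $U\subseteq\Theta$, let $\Lambda(U)$ be the set of $x\in\Sph^2$ such that every neighborhood of $x$ contains two points of some triple in $U$. This is a closed set.

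\subsection{Limit sets of thin regions}
Our first aim is to show that $\Lambda(U)$ is totally disconnected when $U$ is connected and consists of very thin triples. We begin by showing that $S_m$ cannot separate all three points of such a triple.

\begin{lemma}\label{lem:thin}
For each $m$ there is $\delta>0$ such that every $\delta$-thin triple has two points in a common hole of $S_m$.
\end{lemma}

\begin{proof}
Let $K=S_m$ and $R=R(K)$. Let $\epsilon_0$ be given by Lemma \ref{lem:rays}, let $\epsilon_1$ be given by Lemma \ref{lem:shadows}(4) for $r=R$, and set $\eta=\min\{\epsilon_0,\epsilon_1\}/4$. Choose $0<\delta\leq\eta$ so that every element of length at most $2R+1$ sends sets of diameter less than $\delta$ to sets of diameter less than $\eta$.

Suppose that $t$ is $\delta$-thin and has no two points in a common hole. For each $g$, two points of $g^{-1}t$ are joined by an arc of diameter less than $\delta$. This arc must meet $g^{-1}K$, for otherwise its image under $g$ would lie in a hole. Therefore:
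\begin{itemize}
\item[$(*)$] for each $g\in G$ there is $u\in K$ such that $g^{-1}u$ and two points of $g^{-1}t$ lie in a set of diameter less than $\delta$.
\end{itemize}
Call a pair $(g,u)\in G\times K$ \emph{aligned} if $g$ lies on a geodesic ray from $1$ to $u$ and two points of $g^{-1}t$ are within $\eta$ of $g^{-1}u$. By $(*)$ there is an aligned pair with $g=1$.

Given an aligned pair $(g,u)$, we construct another one $(g',u')$ with $|g'|=|g|+1$. Let $u'$ be given by $(*)$ for $g$. Any two pairs of points of $t$ have a point in common, so
$$d(g^{-1}u,g^{-1}u')\leq\eta+\delta<\epsilon_1.$$
Thus either $u=u'$, or no geodesic from $u$ to $u'$ passes within $R$ of $g$. In both cases a ray from $1$ to $u'$ passes within $R$ of $g$, by slimness. Let $g'$ be the element of length $|g|+1$ on this ray. Then $|g'^{-1}g|\leq2R+1$. Applying $g'^{-1}g$ to the set in $(*)$ shows that $(g',u')$ is aligned.

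We obtain aligned pairs $(g_k,u_k)$ with $|g_k|\to\infty$. After passing to a subsequence, $u_k\to u$, the sequence $(g_k)$ is collapsing with repelling point $\xi^-$, and the same two points of $t$ witness alignment for all $k$. The attracting point is $u$ by Lemma \ref{lem:rays}(1). One of the two points, say $y$, differs from $u$, so $g_k^{-1}y\to\xi^-$. Hence $\limsup d(g_k^{-1}u_k,\xi^-)\leq\eta<\epsilon_0$, which contradicts Lemma \ref{lem:rays}(2).
\end{proof}

\begin{lemma}\label{lem:totally}
There is $\delta>0$ such that $\Lambda(U)$ is totally disconnected for every connected set $U$ of $\delta$-thin triples.
\end{lemma}

\begin{proof}
Let $m$ be given by Proposition \ref{prop:uniform_loops}, and let $\delta$ be given by Lemma \ref{lem:thin} for $S_{m+1}$. We may assume that $U\neq\emptyset$. Fix $g\in G$. For each hole $D$ of $S_{m+1}$, consider the set of triples with at least two points in $gD$. These sets are open and pairwise disjoint. They cover $U$, since $g^{-1}U$ consists of $\delta$-thin triples. So $U$ lies in one of them, and hence $\Lambda(U)\subseteq g\overline D$ for some hole $D$.

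Since $\overline D$ is disjoint from $S_m$ and $g$ was arbitrary, $\Lambda(U)$ is disjoint from $GS_m$. By Proposition \ref{prop:uniform_loops}, any two points of $\Lambda(U)$ are separated by a subset of $GS_m$. So $\Lambda(U)$ has no connected subset with more than one point.
\end{proof}

\subsection{Subgroups with totally disconnected limit set}
The next lemma shows that all sufficiently pinched pairs are accounted for by finitely many finitely generated subgroups. These play the role of the boundary subgroups of a compact core.

\begin{lemma}\label{lem:core}
There are $\delta'>0$ and finitely many finitely generated subgroups $F_1,\dots,F_s$ of $G$, with totally disconnected limit sets, such that every $\delta'$-pinched pair has a translate in the limit set of some $F_i$.
\end{lemma}

\begin{proof}
Let $\delta$ be given by Lemma \ref{lem:totally}. Choose a compact connected set $Y_0\subseteq\Theta$ which contains $\{\sep\geq\delta\}$ in its interior and meets its translate by each generator of $G$. Then $Y=GY_0$ is closed and connected, and every triple outside the interior of $Y$ is $\delta$-thin. Let $\delta'$ be the minimum of $\sep$ on $Y_0$.

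\emph{The subgroups.} The frontier $\Fr Y$ is the union of the translates of the compact set $Y_0\cap\Fr Y$. Cover this compact set by finitely many connected, relatively compact, open sets $O_j$ of $\delta$-thin triples. Let $O$ be the union of all the translates of the $O_j$. It has finitely many orbits of components.

Let $V$ be a component of $O$, and let $F$ be its stabilizer. If $gO_j$ and $g'O_j$ both lie in $V$, then $g'g^{-1}\in F$. Hence $V=FO'$, where $O'$ is a finite union of translates of the $O_j$. Since $V$ is connected, $F$ is generated by $\{f\in F: fO'\cap O'\neq\emptyset\}$, which is finite by proper discontinuity. Since $O'$ is relatively compact in $\Theta$, the convergence property shows that $\Lambda(V)$ is the limit set of $F$. It is totally disconnected by Lemma \ref{lem:totally}. We take $F_1,\dots,F_s$ to be the stabilizers of orbit representatives of the components of $O$.

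\emph{Pinched pairs.} Let $a,b$ be $\delta'$-pinched. The set of triples $(a,b,z)$, with $z\in\Sph^2-\{a,b\}$, is connected and disjoint from $Y$. So it lies in a component $U$ of $\Theta-Y$. Letting $z$ tend to $a$ and to $b$, we see that $a,b\in\Lambda(U)$.

We claim that $\Fr U$ is connected. The closed sets $\overline U$ and $\Theta-U$ cover $\Theta$ and intersect in $\Fr U$. Both are connected, because $\Theta-U$ is the union of $Y$ and components of $\Theta-Y$ whose closures meet $Y$. Suppose that $\Fr U$ is a disjoint union of non-empty closed sets $A_0,A_1$, and choose a continuous $\theta\colon\Theta\to[0,\pi]$ equal to $0$ on $A_0$ and to $\pi$ on $A_1$. The map which is $e^{i\theta}$ on $\overline U$ and $e^{-i\theta}$ on $\Theta-U$ is continuous, and it lifts to $\R$ because $\pi_1(\Theta)$ is finite. The lift equals $\theta+c$ on $\overline U$ and $-\theta+c'$ on $\Theta-U$, for constants $c,c'$. Evaluating on $A_0$ gives $c'=c$, and evaluating on $A_1$ gives $c'=c+2\pi$. This contradiction proves the claim.

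Since $\Fr U\subseteq\Fr Y\subseteq O$, the claim puts $\Fr U$ in a single component $V$ of $O$. It remains to show that $\Lambda(U)\subseteq\Lambda(V)$. If $x\in\Lambda(U)-\Lambda(V)$, then some open round disk $Q$ around $x$ does not contain two points of any triple in $\Fr U$. The set of triples with at least two points in $Q$ is connected, meets $U$ and misses $\Fr U$, so it is contained in $U$. But then $Q\subseteq\Lambda(U)$, which contradicts Lemma \ref{lem:totally}.
\end{proof}

Finally, planarity gives enough control on these subgroups to apply Bowditch's theorem.

\begin{lemma}\label{lem:planar}
Let $F$ be a finitely generated convergence group on $\Sph^2$ whose limit set $\Lambda$ is totally disconnected. Then, for some $\delta_F>0$, no pair in $\Lambda$ is $\delta_F$-pinched for $F$.
\end{lemma}

\begin{proof}
This is clear if $\Lambda$ has at most two points. Otherwise $\Lambda$ is a Cantor set on which $F$ acts minimally. By Theorems \ref{thm:cantor} and \ref{thm:pairs}, it suffices to show that $F$ is finitely presented. For this we may pass to a subgroup of index at most two and divide by a finite kernel. So we assume that $F$ preserves orientation and acts faithfully.

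The set $\Omega=\Sph^2-\Lambda$ is a connected, dense, planar surface, and $F$ acts properly discontinuously on it. By Theorem \ref{thm:surface}, $F$ preserves a complex structure on $\Omega$. By Koebe's uniformization theorem, this Riemann surface is a plane domain. Maskit \cite{Mas68} proved that every plane domain is conformally equivalent to one whose conformal automorphisms are all M\"obius transformations. Hence $F$ is isomorphic to a discrete subgroup of $\mathrm{PSL}_2(\mathbb C)$. By Selberg's lemma, $F$ is then virtually the fundamental group of a 3-manifold. Being finitely generated, it is finitely presented by Scott's theorem \cite{Sco73}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fg}]
Let $\delta'$ and $F_1,\dots,F_s$ be as in Lemma \ref{lem:core}, and let $\delta''$ be the minimum of $\delta'$ and the constants $\delta_{F_i}$ of Lemma \ref{lem:planar}. A $\delta''$-pinched pair for $G$ would have a translate in the limit set of some $F_i$. That translate would be $\delta_{F_i}$-pinched for $F_i$, which is impossible.
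\end{proof}

\section{Groups with $\omega$-\sier boundaries}\label{sec:proofs}

We now identify the peripheral subgroups and prove the theorems of the introduction.

\begin{proposition}\label{prop:peripheral}
Suppose that $\partial_M G$ is an $\omega$-\sier space in $\Sph^n$, and that $G$ acts cocompactly on pairs in $\Sph^n$. Then $G$ is hyperbolic relative to a non-empty finite collection of subgroups, with Bowditch boundary $\Sph^n$. Each of these subgroups acts properly and cocompactly on $\R^n$ and has empty Morse boundary.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:convergence}, Corollary \ref{cor:conical} and Theorem \ref{thm:pairs}, the action is geometrically finite. The stabilizer $P$ of a bounded parabolic point $p$ acts properly and cocompactly on $\Sph^n-\{p\}\cong\R^n$, so it is finitely generated. Thus $G$ is hyperbolic relative to representatives of these stabilizers, with boundary $\Sph^n$. There is at least one, since otherwise $G$ would be hyperbolic and $Z$ would be compact.

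Suppose that $P$ contains a Morse ray $\gamma$. Peripheral subgroups are undistorted, and quasi-geodesics of $G$ with endpoints in $P$ stay uniformly close to $P$ \cite[Lemma 4.15]{DS05}. So a quasi-geodesic of $G$ with endpoints on $\gamma$ stays close to a quasi-geodesic of $P$, and hence to $\gamma$. Thus $\gamma$ is Morse in $G$, and it lies at bounded distance from a geodesic ray from $1$ to some $x\in Z$. By Lemma \ref{lem:rays}(1), $x$ is in the limit set of $P$, so $x=p$. But $x$ is conical by Corollary \ref{cor:conical}, and no point is both conical and bounded parabolic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:higher}]
Combine Propositions \ref{prop:Fn} and \ref{prop:peripheral}.
\end{proof}

\begin{varthm}[Theorem \ref{thm:main}]
Let $G$ be a finitely generated group such that $\partial_M G$ is an $\omega$-\sier curve. Then $G$ is hyperbolic relative to a non-empty finite collection of virtually $\Z^2$ subgroups, and its Bowditch boundary is a $2$-sphere. In particular, $G$ is finitely presented.
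\end{varthm}

\begin{proof}
By Remark \ref{rem:curve}, we can identify $\partial_M G$ with an $\omega$-\sier space in $\Sph^2$. By Proposition \ref{prop:fg}, we can apply Proposition \ref{prop:peripheral}. By Theorem \ref{thm:surface}, each peripheral subgroup acts geometrically on the Euclidean or the hyperbolic plane. Its Morse boundary is empty, so the plane is Euclidean and the subgroup is virtually $\Z^2$. A group that is hyperbolic relative to finitely presented subgroups is finitely presented \cite{Osi06}.
\end{proof}

For the last theorem we need two more results. The first is Cannon's conjecture, as proved in \cite{OAI26}: a hyperbolic group whose boundary is a $2$-sphere acts properly, cocompactly and isometrically on $\mathbb H^3$. The second is \cite[Corollary 1.4]{GMS19}: if Cannon's conjecture holds, then a group that is hyperbolic relative to free abelian subgroups, with Bowditch boundary a $2$-sphere, is Kleinian.

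\begin{varthm}[Theorem \ref{thm:kleinian}]
Let $G$ be a finitely generated, virtually torsion-free group. Then $\partial_M G$ is an $\omega$-\sier curve if and only if a finite-index subgroup of $G$ is the fundamental group of a non-compact hyperbolic $3$-manifold of finite volume.
\end{varthm}

\begin{proof}
If $G$ has such a subgroup, apply \cite[Theorem 1.5]{CCS} and the quasi-isometry invariance of the Morse boundary.

Conversely, suppose that $\partial_M G$ is an $\omega$-\sier curve. Let $G_0$ be a torsion-free subgroup of finite index which preserves the orientation of $\Sph^2$. By Theorem \ref{thm:main}, it acts geometrically finitely on $\Sph^2$. Its peripheral subgroups are virtually $\Z^2$ and act freely and cocompactly on the plane, preserving orientation, so they are isomorphic to $\Z^2$. The two results quoted above show that $G_0$ is Kleinian. Passing to a further subgroup of index at most two, we may assume that it is the fundamental group of an orientable hyperbolic 3-manifold.

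It remains to arrange finite volume. By Thurston's hyperbolization theorem applied to a compact core (see \cite{Kap01}), $G_0$ is isomorphic to a geometrically finite Kleinian group $\Gamma$ whose maximal parabolic subgroups all have rank two. Both these and the peripheral subgroups of $G_0$ are exactly the maximal $\Z^2$ subgroups. So the limit set of $\Gamma$ is homeomorphic to the Bowditch boundary of $G_0$, and is therefore all of $\partial\mathbb H^3$. A geometrically finite group with full limit set has finite covolume. The quotient is non-compact because $\Gamma$ contains $\Z^2$.
\end{proof}

\end{document}
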